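# The crossing number of a satellite knot and its companion

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The crossing number $c(K)$ of a knot $K$ is hard to bound from below, and a standard test case is the satellite construction. Let $V$ be a regular neighbourhood of a non-trivial knot $L$ in $S^3$. Let $K$ be a knot in $V$ that is not a core curve and is not contained in a ball in $V$. We call $K$ a *satellite* with *companion* $L$. Its *wrapping number* $w$ is the least number of points in which it meets a meridian disc of $V$. It is conjectured that $c(K)\ge c(L)$ (Problem 1.67 in [8]), and even that $c(K)\ge w^2c(L)$. The best linear bound known for all satellites is Lackenby's inequality $c(K)\ge c(L)/10^{13}$ [10]; see [7] for a recent account. We reduce the constant to 16.

**Theorem 1.1.** *If $K$ is a satellite knot with companion $L$, then $c(K)\ge c(L)/16$.*

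When $w=1$, the companion is a connected summand of $K$. For connected sums, Lackenby [9] obtained the constant 152, and we improve this too.

**Theorem 1.2.** *For any knots $K_1,\dots,K_m$,*
$$c(K_1\sharp\dots\sharp K_m)\ \ge\ \frac{c(K_1)+\dots+c(K_m)}{16}.$$

Freedman and He [2] bounded $c(K)$ below in terms of the winding number and the genus of $L$. Ito [3] gave linear bounds for satellites and connected sums, with constants depending on braid indices. A recent preprint of Kawauchi [6] announces that crossing number is additive. That would supersede Theorem 1.2 and the case $w=1$ of Theorem 1.1, but we have not verified it and do not use it. Ketchell [7] recently proved that $c(K)\ge \frac25(w^2c(L))^{1/11}$. We raise this exponent to $1/2$.

**Theorem 1.3.** *If $K$ is a satellite knot with companion $L$ and wrapping number $w$, then $c(K)\ge w^2/961$. Consequently,*
$$c(K)\ \ge\ \tfrac1{124}\,\big(w^2c(L)\big)^{1/2}.$$

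We do not prove either of the two conjectures, nor a bound of order $w^2c(L)$.

Our strategy is that of [9] and [10]. We place $\partial V$ in normal form with respect to a minimal diagram of $K$. We then look for a copy of $L$ that avoids the *parallelity bundle*, the union of the regions between parallel sheets. There are two new ingredients.

The first is a cell structure with one tetrahedron for each crossing. In it, the part of any normal surface that avoids the parallelity bundle is carried, together with $K$, by a graph with at most four strands along each edge of the diagram. This is the source of the number $16=4^2$.

The second is a way of finding $L$ itself, rather than one of its cables. In [10] this requires the core curve theorem of [11], a separate treatment of 2-cables, and a passage to a larger companion. We use none of these. Once $\partial V$ is in normal form, we forget that $K$ lies in $V$, and minimise weight over all normal tori in the same isotopy class *in $S^3$*. We then push the torus across $K$ and shrink $V$. By minimality, this exposes a meridian disc lying in a single face, and the required curve can be read off. The shrinking procedure is a version of the barrier arguments of Jaco and Rubinstein [4].

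Section 2 sets up the normal form, and Section 3 describes the associated handle structures. Section 4 constructs the graph and counts its crossings. Theorems 1.2, 1.1 and 1.3 are proved in Sections 5, 6 and 7.

## 2. Standard surfaces from a diagram

Fix a diagram $D\subset S^2$ of a non-trivial knot $K$, with $n=c(K)$ crossings. Regard $S^3$ as $S^2\times[-1,1]$ together with two *polar balls*. The cell structure on $S^2$ dual to $D$ has one square for each crossing, and these squares are embedded because $D$ is reduced. The products of its vertices, edges and squares with $[-1,1]$ are called *posts*, *walls* and *columns*.

We use the following model for a column. Start with a cube, the *box*, with north, south, east and west side faces. To its top face attach a solid half-cylinder, the *roof*, whose *axis* runs from west to east along the middle of that face. To its bottom face attach another, the *cellar*, whose axis runs from south to north. The posts are the vertical edges of the box. The top and bottom of the column are the curved surfaces of the roof and cellar. Each wall consists of a side face of the box and one end of the roof or cellar.

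A *marking* of a column is an orientation-preserving identification with this model that respects posts, walls, top and bottom, and for which the over-strand of $D$ joins the east and west walls. Markings of adjacent columns need not agree in any further way.

Let $\mathsf N,\mathsf S$ be the north and south edges of the top face of the box. Let $\mathsf E,\mathsf W$ be the east and west edges of the bottom face. In each of these two faces, crush every line parallel to the axis to a point. The box becomes a tetrahedron with vertices $\mathsf N,\mathsf S,\mathsf E,\mathsf W$, whose edges come from the four posts and the top and bottom faces. The *normal discs* in the box are the preimages of the normal triangles and quadrilaterals. A quadrilateral is *horizontal* if it separates $\mathsf N,\mathsf S$ from $\mathsf E,\mathsf W$, and is *diagonal* otherwise. An *arch* is a half-cylindrical surface in the roof or cellar, coaxial with it and running its full length.

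**Definition 2.1.** A closed surface $F\subset S^2\times(-1,1)$ is *standard*, with respect to given markings, if it meets each box in normal discs and each roof and cellar in arches. Its *weight* is its number of arches plus its number of intersections with the posts.

The boundaries of slightly enlarged polar balls are standard. We call them the *polar spheres*, and write $F^+$ for their union with $F$. They contribute a triangle of each type to each box, and an outermost arch to each roof and cellar. We disregard the parts of the columns lying beyond them.

Consider how $F^+$ meets an east wall; the other walls are similar. If the east face contains equally many arcs cutting off $\mathsf N$ and $\mathsf S$, then the arches join them in pairs, and every arc in the wall runs from one post to the other. Such arcs, and such a wall, are called *level*. Otherwise the surplus arcs are joined to each other. They form a nested family of *folds*, which begin and end on the same post and surround the end of the axis. The wall is then *folded*.

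The regions of a wall between parallel arcs are *slabs*. A folded wall has two further regions. The *centre* lies inside the innermost fold. The *tripod* is bounded by the outermost fold $f$, the level arc $t$ above it, and the level arc $b$ below it.

In each wall, join the ends of the axes of the two adjacent columns by an arc. In a folded wall we take this arc in the centre. In a level wall we take it to cross each level arc at most once. These arcs and the axes form a copy $K^*$ of $K$.

A *decomposing system* for $K$ is a finite union of disjoint spheres, each meeting $K$ transversely in two points. If $Z$ is the closure of a complementary region, then $Z$ minus a neighbourhood of $K$ is the exterior of a knot $K_Z$, and $K$ is the connected sum of these knots. The system is *complete* if every $K_Z$ is prime or trivial. By Schubert's theorem [14], complete systems exist, and their non-trivial $K_Z$ are the prime summands of $K$.

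**Proposition 2.2.** *(i) If $K$ is a satellite in $V$ with $w\ge2$, then $\partial V$ is isotopic to a standard torus.*

*(ii) There is a standard surface that is a complete decomposing system for its associated knot $K^*$.*

*Proof.* Place $K$ in $S^2\times(-1,1)$ so that it projects to $D$. It meets each wall once. The vertical line through that point is the *spine* of the wall. It cuts the wall into two halves, and is itself cut into two halves by $K$. In each column, the vertical rectangles above the over-strand and below the under-strand are the *curtains*.

We allow three moves on a surface transverse to $K$:

- isotopy through such surfaces;
- surgery along a disc that meets $K$ at most once;
- deletion of a sphere bounding a ball that meets $K$ in at most an unknotted arc.

In case (i), a surgery disc has inessential boundary because $w\ge2$, and so by parity it misses $K$. After deleting the resulting sphere, the torus is unchanged up to isotopy in $S^3-K$. In case (ii), surgery along a disc missing $K$ likewise changes nothing. Surgery along a disc meeting $K$ once splits one $K_Z$ into two summands and leaves the others unchanged. So the system remains complete.

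Among the resulting surfaces that miss the polar balls and are in general position, choose $F$ to minimise the following, in lexicographical order:

1. the number of points on the posts;
2. the number of points on the spines;
3. the number of *spanning arcs*, that is, arcs in curtains joining the two vertical sides;
4. the number of components of intersection with the half-walls and curtains.

By the usual innermost curve and outermost arc arguments, no half-wall or curtain contains a closed curve of $F$, or an arc with both ends on one post or on one half of a spine. No curtain contains an arc with both ends on $K$, since an outermost one would exhibit a sphere to delete. No wall contains a closed curve around $K$, since we could surger along an innermost one. So each wall meets $F$ in level arcs and a nested family of folds around $K$.

Besides spanning arcs, a curtain can contain only *corner arcs*, which run from $K$ to a spine. There are none at a folded wall. Otherwise, the innermost one would end on the innermost fold. Sliding its point of $F\cap K$ through the wall would free that fold from $K$, and we could then push the fold off the post. Slide all corner arcs into thin collars of the walls. In each collar, $F$ is a product, and $K$ crosses it only along level arcs. No level arc is crossed twice, or there would again be a sphere to delete.

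Now mark each column, minus these collars, so that its axes are the strands of $K$, and its roof and cellar are thin neighbourhoods of the curtains. Then $F$ meets the roof and cellar in arches, and the side faces of the box in normal arcs. After surgeries, we may assume that it meets the box in discs.

Suppose one of these discs is not normal. Then it meets some edge of the tetrahedron twice. So the box contains a disc, with interior disjoint from $F$, whose boundary consists of an arc in $F$ and an arc $\sigma$. Here $\sigma$ either lies in a post, or runs across the top or bottom face between adjacent lines of $F$.

If $\sigma$ lies in a post, an isotopy across this disc reduces (1). If $\sigma$ lies in the top or bottom face and misses the axis, such an isotopy removes two spanning arcs. If $\sigma$ crosses the axis, the disc extends under the innermost arch to a surgery disc meeting $K$ once, and surgery replaces a spanning arc by two corner arcs. The last two moves leave (1) and (2) unchanged. So each case contradicts minimality. $\square$

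## 3. Handle structures and parallelity bundles

Let $F$ be a standard surface. Thicken each wall into a *collar* in which $F^+$ is a product.

Each side face of a box is cut by $F^+$ into *rectangles* and one *hexagon*. The sides of these regions that do not lie in $F^+$ are their *legs*. Each leg lies in a post or in the top or bottom face. The three normal arcs bordering the hexagon are *central*.

In a folded wall, the central arcs lie in $t$, $b$ and $f$. In a level wall, the hexagon lies in the slab containing the end of the axis. Two of its central arcs are then joined by the innermost arch and lie in one level arc, and the third lies in the other level arc bounding that slab.

The box is cut into *slabs* between parallel discs, and *central pieces*. There is one central piece, a truncated tetrahedron, if there are no quadrilaterals. Otherwise there are two, which are prisms. The boundary of a central piece consists of hexagons, *central discs*, and one strip between each pair of its central discs. We call these strips *flanks*.

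The part of a roof or cellar inside its innermost arch is a *vault*. It is *polar* if that arch lies in a polar sphere. The vault and its arch are *flat* if the walls at both ends are level. A flat vault stands on a flank between two triangles. Polar vaults are flat.

Let $Z$ be the closure of a component of $S^3-F$. After thickening the side faces and posts, $Z$ is a union of:

- 0-handles, which are the pieces of the boxes and collars;
- 1-handles, which are the thickened rectangles and hexagons;
- 2-handles, which are the thickened segments of posts and the regions between consecutive arches;
- vaults, each attached to the handles along a disc;
- possibly, polar balls.

A *substructure* $Z'$ is a union of some of these which contains, with each member, everything to which it is attached. We also require it to contain all or none of the members incident to a given polar sphere. A leg is *covered* if the 2-handle or vault attached along it lies in $Z'$.

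We *collapse* $Z'$ as follows. First remove all its non-polar vaults. Then, as long as some 1-handle has exactly one covered leg, remove it together with the 2-handle covering that leg. Nothing incident to a polar sphere is ever removed, since a 1-handle incident to one has at least two legs incident to it. The result $Z_1$ is isotopic to $Z'$. A 1-handle of $Z_1$ is *bare* if none of its legs is covered.

**Lemma 3.1.** *Let $Z_2$ be obtained from $Z_1$ by removing all bare 1-handles and then all isolated 0-handles. Then $\partial Z_2$ is isotopic to a standard surface. If some 2-handle or vault of $Z$ is missing from $Z_1$, this surface has smaller weight than $F$.*

*Proof.* No rectangle or hexagon has exactly one leg covered by $Z_1$. So the legs of a slab in a box are all covered or all uncovered, and the same holds for the legs in a flank.

In a central piece, any three central discs meet a common hexagon. Hence being equal or joined by an uncovered flank is an equivalence relation on its central discs. If there is just one class, the piece is not in $Z_2$. Otherwise each class, with its uncovered flanks, gives a disc that meets each edge of the tetrahedron at most once. This disc is normal. In a roof or cellar, $\partial Z_2$ consists of some of the old arches.

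Now consider a region $\rho$ of a wall. If the end of a 2-handle between two arches crosses $\rho$, it is separated by a rectangle from a post segment of $\rho$. So it survives exactly when that segment does. It follows that the surviving part of $\rho$ is the same at both ends of the collar: it is $\rho$ with its uncovered post segments pushed in, or is empty. So $\partial Z_2$ is a product in each collar.

Finally, each missing 2-handle removes two arches or two points on a post, and each missing non-polar vault removes one arch. $\square$

**Corollary 3.2.** *Suppose that $Z'$ is a solid torus or a non-trivial knot exterior, and that some 2-handle or vault of $Z$ is missing from $Z_1$. Then either $\partial Z'$ is isotopic to a standard torus of smaller weight than $F$, or $Z'$ is a solid torus and the cocore of some bare 1-handle is a meridian disc of $Z_1$.*

*Proof.* If all these cocores are inessential, then cutting along them only splits off balls. $\square$

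The *parallelity bundle* $\mathcal B$ of $Z$ is the union of its 2-handles, its non-flat vaults, its rectangular 1-handles, its slabs in boxes, and all its pieces of collars except the tripods and the slabs that meet $K^*$. The components of $\mathcal B$ are *cells*. We write $H=\mathcal B\cap\partial Z$.

A cell without vaults is an $I$-bundle whose fibres join adjacent sheets of $F^+$. A cell with vaults has the same structure, except that its fibres shrink to points along the crests of innermost arches and the tips of innermost folds. Its intersection with $F^+$ is therefore connected. In the next lemma, we push each axis slightly into its vault.

**Lemma 3.3.** *Each component of the frontier of $\mathcal B$ in $Z$ is an annulus disjoint from $K^*$ or a disc meeting $K^*$ twice. Discs occur only if $Z$ has a non-flat vault. Each annulus either contains a flank, or encircles an arc of $K^*$ within a single slab of a collar.*

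*Proof.* The frontier consists of bands of fibres, together with half-discs at those ends of non-flat vaults that lie in level walls. Each half-disc caps off a band. So a component is a closed band, which is two-sided and hence an annulus, or a band with two caps. The knot $K^*$ enters or leaves $\mathcal B$ exactly at the caps.

An annulus that runs along a leg of a hexagon continues along a flank. Any other annulus lies on a slab of a collar that meets $K^*$ but has no hexagon attached. $\square$

## 4. A graph with few crossings

We associate to $F$ a graph $\Gamma\subset S^3$ with three kinds of edges.

*Surface edges.* Place a vertex in each central disc, and in each arc of a wall that contains a central arc. For each central arc, join the vertices on either side of it by an edge in $F^+$. There is one exception. We regard a flat arch and the two triangles on which it stands as a single central disc, joined by a single edge to each of the walls at the ends of the arch.

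*The knot $K^*$.* We arrange that it passes through a vertex on each level arc that it crosses, adding such vertices where necessary.

*Rungs.* These are short arcs on the boundaries of the pieces of the boxes.

- (R1) One rung crosses each flank that is not the floor of a flat vault, avoiding the axes. It joins surface edges of that central piece in the two adjacent central discs.
- (R2) If a non-flat vault stands next to a central disc, one rung joins its axis to one such disc.
- (R3) If a slab lies between two central discs, a rung joins them. If a slab meets both axes but no central disc, a rung joins the axes.

The exact points at which the rungs are attached will not matter in later sections, and we choose them below.

For a complementary region $Z$, let $G\subset\partial Z$ consist of the vertices in $\partial Z-H$ and the surface edges belonging to hexagons in $Z$. By construction, $\partial Z-H$ is a regular neighbourhood of $G$.

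**Proposition 4.1.** *Let $\gamma_1,\dots,\gamma_k$ be simple closed curves in $\Gamma$, no two with a common edge. Then $c(\gamma_1)+\dots+c(\gamma_k)\le16n$.*

*Proof.* We draw $\Gamma$ by vertical projection in the model columns, with no crossings in the collars. It then suffices to arrange that the curves have at most 16 self-crossings in each column. Orient $K^*$.

*The collars.* Four strands pass through a folded wall. They lie on $t$, $b$, $f$ and the axis $a$. Their *standard order* is $t,b,f,a$, starting from the post that the folds do not meet. At a level wall, a column sends three strands: the axis $a$, and strands on the level arcs $t$ and $b$ just above and below it. Their standard order is $t,a,b$ from left to right.

With these orders at both ends, a collar needs no crossings. In a folded wall, we can keep the strand on $f$ at the tip of that fold, with the strands on $t$ and $b$ to one side. In a level wall, everything is ordered by height.

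*The ends of a box.* In the east face, the central arcs cut off $\mathsf S,\mathsf E,\mathsf N$. We let the surface edges cross them in this order from south to north. Similarly we use the order $\mathsf S,\mathsf W,\mathsf N$ in the west face, and the orders $\mathsf W,\mathsf N,\mathsf E$ and $\mathsf W,\mathsf S,\mathsf E$ from west to east in the north and south faces.

If the wall is folded, the axis lies beyond all three edges, on the side of the folds. If it is level, the axis lies between the outer two, and we put it on the side of the middle edge that the standard order requires. Passing to the standard order costs:

- nothing at a folded east or west wall;
- one crossing, exchanging $t$ and $b$, at a folded north or south wall;
- nothing at the end of a flat vault, where only one outer edge is present and we may choose which;
- two crossings at any other level wall, where one outer edge passes the axis and the middle edge to reach the other.

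*The inside of a box.* The graph lies in layers. From the top, these are the upper axis, the triangles at $\mathsf N$ and $\mathsf S$, the quadrilaterals, the triangles at $\mathsf E$ and $\mathsf W$, and the lower axis. An edge crossing a flat arch passes round the outside of its axis. The layers determine every crossing. A rung may be placed between neighbouring strands, or at a crossing of the two strands that it joins, without adding a crossing.

*Case 1. There are no quadrilaterals.* The triangles at $\mathsf N$ and $\mathsf S$ give two west–east lines, with spurs to the north and south walls. The rung or flat arch between these triangles joins the spurs into a south–north line. The triangles at $\mathsf E$ and $\mathsf W$ are symmetrical. With the axes, we obtain part of a grid with four lines in each direction.

Four of the sixteen grid points are vertices. The rungs along posts sit at crossings, and rungs of type (R2) join neighbouring lines. Every level wall is at the end of a flat vault, so the ends cost at most 2. The total is at most 14.

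*Case 2. There are diagonal quadrilaterals.* By symmetry, suppose they separate $\mathsf N,\mathsf E$ from $\mathsf S,\mathsf W$. One prism gives three edges turning from the east wall to the north wall. The outermost lies on a quadrilateral, and the other two cross once. Its rungs join neighbouring strands. The other prism is the same, in the south-west corner.

The upper axis lies above everything else, so we may choose its route. If both its ends are northernmost, or both southernmost, draw it along that side, where it crosses three surface edges. Otherwise draw it along the diagonal between the two prisms. It crosses at most two surface edges to get there, and at most one more edge where the prisms are joined. The lower axis is similar. The axes cross once, and a rung between them sits at that crossing.

Each axis has at most one end in a level wall, so the ends cost at most 5. The total is at most $2+6+1+5=14$.

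*Case 3. There are horizontal quadrilaterals.* The upper prism and upper axis give a family of parallel strands running from west to east. The lower prism and lower axis give a family running beneath them from south to north. The walls at the two ends of a family are either both level, or both folded with folds on the same side. So we may put each family in standard order along its whole length, and the ends cost nothing.

A family between level walls has three strands, and two rungs that each cross the axis. A family between folded walls has four strands. Its rungs join neighbouring strands, except for the *long rung* from $t$ to $f$, which crosses $b$. A rung of type (R3) sits at the crossing between the strands on the two quadrilaterals. If there is only one quadrilateral, this crossing is a vertex.

So there are at most 15 crossings, unless both families have four strands, when there are at most 18. In that case, put each long rung immediately beside the region where the families overlap, with the family's other rungs further out. Suppose more than 16 crossings are self-crossings of the $\gamma_i$. Then one curve contains a long rung and both the strands that it joins, all the way across the overlap. This U-turn can be pulled back through the overlap, which removes at least six crossings. $\square$

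## 5. Composite knots

The parallelity bundle may contain meridians, and then no longitude avoids it. The next lemma deals with this by cutting along the resulting annuli.

**Lemma 5.1.** *Let $Z$ be a complementary region of a non-empty standard surface $F$, and suppose that one of the following holds.*

*(A) $F$ is a decomposing system for $K^*$, and $X$ is $Z$ minus a thin neighbourhood of $K^*$.*

*(B) $F$ is a torus, and $X=Z$ is a non-trivial knot exterior whose vaults are all flat. Each component of $H$ is planar, and some curve in $H$ is a meridian.*

*Then the knot with exterior $X$ is the connected sum of some disjoint simple closed curves in $\Gamma$. These run only along $G$, along rungs in central pieces of $Z$, and, in case (A), along $K^*\cap Z$.*

*Proof.* In both cases, every essential curve in $H$ is a meridian of $X$, and a component of $H$ containing one has exactly two meridional boundary curves.

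Such a boundary curve does not bound a disc of the frontier of $\mathcal B$. In case (B) there are no such discs, and in case (A) we would obtain a sphere meeting $K^*$ three times. So by Lemma 3.3 it lies in a frontier annulus, whose other boundary curve is also a meridian. Let $\mathcal A$ be the union of these annuli.

They extend to disjoint decomposing spheres. So $\mathcal A$ cuts $X$ into knot exteriors, and the connected sum of the corresponding knots has exterior $X$. Each of these knots is represented by any simple closed curve in the boundary of its piece that meets the meridian once.

Consider first a piece containing a cell $C$ incident to $\mathcal A$. Suppose that $C\cap F^+$ is connected. Its two meridional boundary curves then bound both an annulus of $\mathcal A$ and an annulus in $F$. In case (A), these two annuli form a torus that misses $K^*$ and separates $C$ from some points of $K^*$. So in both cases $C$ contains no vault, and is a twisted $I$-bundle. It contains a Möbius band whose boundary is inessential or meridional in $\partial X$. This gives a projective plane in $S^3$, which is impossible.

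So $C$ is a product $I$-bundle, and the piece is bounded by two annuli of $\mathcal A$ and two annuli in $F$. The fibres over an arc joining the former two annuli form a disc whose boundary meets the meridian once. Hence this piece gives the trivial knot. So does a piece lying within a single slab of a collar. We discard all these pieces.

The boundary of any other piece is a cyclic union of annuli of three kinds. The first are components of $\mathcal A$, and by Lemma 3.3 each is crossed by a rung. The second, which occur only in case (A), are tubes around arcs of $K^*$. The third lie in $F$ and contain no essential curve of $H$. The two boundary curves of an annulus of the third kind therefore lie in the same component of $\partial Z-\operatorname{int}H$, and are joined by a path in $G$. Distinct annuli use distinct components of $G$.

These rungs, arcs of $K^*$ and paths form a simple closed curve in $\Gamma$. It is isotopic to a curve in the boundary of the piece that meets the meridian once. Different pieces give disjoint curves. $\square$

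*Proof of Theorem 1.2.* Let $K=K_1\sharp\dots\sharp K_m$. Crossing number is subadditive, so it suffices to bound the sum of the crossing numbers of the prime summands of $K$. We may assume that there are at least two of them.

Take the standard complete decomposing system given by Proposition 2.2(ii), and apply Lemma 5.1(A) to each complementary region. Curves from different regions share no edge, because each hexagon, each central piece and each edge of $K^*$ lies in just one region. By Proposition 4.1,
$$\sum_Z c(K_Z)\le16\,c(K).\qquad\square$$

## 6. Proof of the main theorem

If $w=1$, then $L$ is a summand of $K$, and Theorem 1.2 applies. So suppose that $w\ge2$. By Proposition 2.2(i), $\partial V$ is isotopic to a standard torus. This is the only use we make of the inclusion $K\subset V$.

Choose a torus $T$, and markings, of least weight among all standard tori isotopic to $\partial V$ in $S^3$. From now on, $V$ denotes the solid torus bounded by $T$, and $X$ denotes the knot exterior on the other side. The symbols $\mathcal B$, $H$ and $G$ refer to $X$. By Proposition 4.1, it suffices to express $L$ as a connected sum of disjoint curves in $\Gamma$.

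**Claim 1.** *Every vault in $X$ is polar, some vault in $V$ is not polar, and no arch of $T$ is flat.*

If $X$ had a non-polar vault, Corollary 3.2 would give a torus of smaller weight. If $T$ had no arches, it would consist of horizontal quadrilaterals and would be a covering space of $S^2$. So there is a non-polar vault, and it lies in $V$. Finally, a flat arch of $T$ could be pushed down into its box. It would merge with its two triangles to form a horizontal quadrilateral, reducing the weight.

**Claim 2.** *We may assume that every simple closed curve in $H$ is inessential in $T$.*

By Claim 1, $\mathcal B$ is an $I$-bundle. Suppose that a component $H_0$ of $H$ contains an essential curve, and let $C$ be its cell.

If $H_0$ has genus one, then all other components of $\mathcal B\cap T^+$ are planar, so $C$ is twisted. Cap off each boundary curve of its base surface using half of a frontier annulus and a disc of $T-H_0$. This gives a Klein bottle in $S^3$, which is impossible.

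So $H_0$ is planar, and has two essential boundary curves. If they are meridians, Lemma 5.1(B) finishes the proof of the theorem. If their slope is integral, then $G$ contains a simple closed curve of that slope. This is a copy of $L$, and again we are done.

Suppose that the slope is neither meridional nor integral. The frontier of $C$ includes one or two annuli with essential boundary. They are incompressible. An essential annulus in a knot exterior has meridional or integral slope [1, Lemma 15.26], so these annuli are boundary parallel.

They cut off a submanifold $Q\supset C$ bounded by a torus. The fibres over a suitable arc form a compressing disc for $\partial Q$: use an arc joining the two annuli if $C$ is a product, and an orientation-reversing arc if $C$ is twisted. So $Q$ is a solid torus. If neither parallelity region contained $C$, then $X$ would be homeomorphic to $Q$, which is absurd.

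So one parallelity region contains $C$. Removing it leaves a substructure that is isotopic to $X$ and has fewer 2-handles. By Corollary 3.2, this contradicts the choice of $T$, and the claim is proved.

We now collapse $V$, taking care over the order. Call a 1-handle of $V$ *bad* if it is a rectangle that has no central arc and no leg on a vault. Let $\mathcal R$ be the graph whose vertices are the 2-handles of $V$ and whose edges are the bad 1-handles. Whenever we remove a 2-handle, we immediately remove all the others in its component of $\mathcal R$, collapsing along the edges of a maximal tree.

Let $V_1$ be the resulting solid torus. By Claim 1, Corollary 3.2 and the minimality of $T$, the cocore $\delta_0$ of some bare 1-handle $h_0$ is a meridian disc of $V_1$.

Note that $H$ contains every non-central normal arc of $T$, and every disc in which $T$ meets a 2-handle of $V$.

**Claim 3.** *The cocore $\delta$ of a bad bare 1-handle is inessential in $V_1$.*

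This handle is an edge of $\mathcal R$ that closes up a cycle with one of the chosen trees. The fibres over this cycle form an annulus or Möbius band $A\subset V$, with $A\cap V_1=\delta$ and $\partial A\subset H$. By Claim 2, $\partial A$ is null-homologous in $T$, so $A$ is trivial in $H_2(V,T;\mathbb Z/2)$. Hence every closed curve in $V_1$ meets $\delta$ an even number of times. So $\delta$ is not a meridian disc.

In particular, $h_0$ is not bad. A *face* of a handle $h$ of $V_1$ is a component of $h\cap\partial V_1$. A face of a 1-handle is *good* if it contains a central arc or meets an axis. The faces of 0-handles and the good faces of 1-handles are the vertices and edges of a graph $\Delta$. The handle $h_0$ has a single face, which is an edge $e_0$ of $\Delta$.

**Claim 4.** *The edge $e_0$ lies on a simple cycle of $\Delta$.*

Suppose not. Colour black the vertices that are joined to one chosen end of $e_0$ in $\Delta-e_0$, and colour the others white. Extend the colouring over the faces of 1-handles, changing colour only when the two ends differ. Then extend it over the faces of 2-handles, which are discs.

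The boundary of the black region consists of $\partial\delta_0$, boundaries of cocores of bad bare handles, and curves in $H$. Curves of the second kind are inessential in $\partial V_1$ by Claim 3. Curves of the third kind are null-homotopic in $X$ by Claim 2. They are therefore inessential in $\partial V_1$, which is incompressible in the exterior of $V_1$. So $\partial\delta_0$ is null-homologous mod 2 in $\partial V_1$, a contradiction.

This cycle of faces carries a simple closed curve on $\partial V_1$ that meets $\partial\delta_0$ once. That curve is a copy of $L$. Its isotopy class does not depend on which embedded arcs we choose in the faces. In a 0-handle all of whose legs are uncovered, we may use any unknotted arc.

**Claim 5.** *The curve can be chosen in $\Gamma$.*

First consider a vertex of the cycle that is a face of a piece of a collar.

- In a tripod, the two edges of the cycle come from the hexagons at its two ends. They contain central arcs lying in a common arc of the wall. We use the two corresponding surface edges.
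- In a centre, all legs are uncovered, and we use $K^*$.
- In a slab, the two edges again contain central arcs lying in a common arc of the wall, with one exception. The slab may have all its legs uncovered, contain no end of an axis, and have a central arc in each of its two sides. It then lies between the ends of the two axes in a level wall, and we cross it along $K^*$.

Now consider a vertex that is a face of a piece of a box. By the choices just made, the curve enters and leaves it along surface edges or axes. We must join these within the face.

- A face of a slab with covered legs is a single disc, and we pass through its vertex.
- In a slab with uncovered legs, the rungs (R2) and (R3) connect all the axes and central discs on its boundary.
- A face of a central piece is one equivalence class of central discs, as in the proof of Lemma 3.1. These discs are connected by the rungs (R1) across uncovered flanks. Any axis in the face is connected to them by a rung (R2).

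Paths in different faces are disjoint. So we obtain a simple closed curve in $\Gamma$ that is a copy of $L$. Proposition 4.1 now gives $c(L)\le16n=16\,c(K)$, which proves Theorem 1.1. $\square$

## 7. The wrapping number

The proof of Theorem 1.3 combines the sweep-out argument used for the trunk of satellites [5] with planar separators. A similar combination appears in [13]. We use the theorem of Lipton and Tarjan [12]: the vertices of a planar graph with $m$ vertices can be partitioned into sets $A$, $B$ and $C$ such that $|A|,|B|\le2m/3$, $|C|\le\sqrt{8m}$, and no edge joins $A$ to $B$.

*Proof of Theorem 1.3.* Number the crossings of $D$ by listing $A$, then $C$, then $B$, ordering $A$ and $B$ recursively in the same way. Each edge of $D$ spans an interval of numbers. An edge whose closed interval contains a given $x\in\mathbb R$ has an end in the separator of one of the nested blocks containing $x$. So the number of such edges is at most
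$$4\sum_{j\ge0}\sqrt{8n(2/3)^j}\ <\ 62\sqrt n.$$

Choose a smooth function $h$ on $S^2$ that takes the value $i$ at the $i$th crossing and is monotone along each edge. Define $g(p,z)=h(p)+\epsilon z$ on $S^2\times[-1,1]$. We may take $z$ to be constant along $K$ near the crossings. Then for small $\epsilon>0$, each level set of $g$ meets $K$ at most $62\sqrt n$ times. Each level set also projects injectively to $S^2$, and so is planar.

Isotope $T=\partial V$, in the complement of $K$, so that it lies in $S^2\times(-1,1)$ and $g|_T$ is a Morse function with distinct critical values. Since $T$ is a torus, some generic level contains a curve that is essential in $T$. Cap off that component of the level set in the polar balls to obtain a sphere.

This sphere contains two disjoint discs whose boundaries are essential in $T$ and whose interiors meet $T$ only in inessential curves. Surgery along subdiscs of $T$ turns each of them into a meridian disc of $V$, without adding intersections with $K$. Hence $2w\le62\sqrt n$, that is, $c(K)\ge w^2/961$. Multiplying this inequality by that of Theorem 1.1 and taking square roots gives the second assertion. $\square$

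The factor 16 in Theorem 1.1 arises when the curve uses all four strands along both branches of a crossing. To lower it by this method, one would have to show that a longitude can usually avoid some side of each tripod. A bound of order $w^2c(L)$ seems to need a further idea, since the proof in Section 6 discards $K$, and with it the wrapping number, at the first step.
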